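\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage{hyperref}

\newtheorem*{conjectureCI}{Hartshorne Conjecture}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\sO}{\mathscr{O}}
\newcommand{\sI}{\mathscr{I}}
\newcommand{\nP}{\mathbf{P}}
\newcommand{\nZ}{\mathbf{Z}}
\newcommand{\nQ}{\mathbf{Q}}
\newcommand{\nR}{\mathbf{R}}
\newcommand{\nC}{\mathbf{C}}
\newcommand{\nF}{\mathbf{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\Pic}{\operatorname{Pic}}

\title[Small codimension and superpolynomial degree]{Smooth projective varieties of small codimension\\ and superpolynomial degree}
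\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14M07, 14M10, 14N25, 11R44}
\keywords{Hartshorne conjecture, small codimension, normal bundle, Chern roots, Harder--Narasimhan filtration}

\begin{document}

\begin{abstract}
Hartshorne's conjecture on complete intersections is known for varieties whose degree is less than their dimension $n$. We prove it for all but a proportion $n^{-1+o(1)}$ of the degrees up to $n^k$, for every $k$, and in each fixed codimension for almost all degrees up to $\exp(n^c)$. The main step shows that, in these ranges, the variety is a complete intersection unless two Chern roots of its normal bundle are large and nearly equal. Granting the recently announced zero-free half-plane for Dedekind zeta functions, we reach $\exp(n^c)$ in all codimensions at once, with an explicit set of excluded degrees.
\end{abstract}

\maketitle

\section{Introduction}

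\noindent We work over $\nC$. The letter $X$ always denotes a smooth irreducible non-degenerate subvariety of $\nP^r$. We write $n$, $e=r-n$, and $d$ for its dimension, codimension, and degree, $H$ for the hyperplane class, and $N$ for the normal bundle. Our subject is the following problem.

\begin{conjectureCI}[{\cite{Hartshorne}}]
Every $X \subseteq \nP^r$ with $n \geq 2e+1$ is a complete intersection.
\end{conjectureCI}

The conjecture is known when $d$ is small in terms of $n$. Barth--Van de Ven \cite{Barth} obtained a degree bound of order $n^{1/2}$, and Bertram--Ein--Lazarsfeld \cite{BEL} the bound $r/2e$. Park \cite[Theorem 1.2]{Park} proved the conjecture for
$$
d \leq \sqrt[3]{(n+e^2-2e+2)^2/2}+2,
$$
and Fedorov \cite{Fedorov} has recently reached $d \leq n-1$ by proving the Barth--Ionescu conjecture. In codimension two, bounds quadratic in $n$ come from the work of Ran \cite{Ran} and Holme--Schneider \cite{HS}.

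We go past every polynomial bound, at the price of leaving out a sparse set of degrees. Let $\cB(n,e)$ be the set of degrees of those $X$ of dimension $n$ and codimension $e$ which are not complete intersections, and put
$$
\cB(n):=\bigcup_{2e+1 \leq n} \cB(n,e).
$$
Thus $d \notin \cB(n)$ means that Hartshorne's conjecture holds for \emph{every} variety of dimension $n$ and degree $d$.

\begin{theorem}\label{thm:main}
For each integer $k \geq 2$, there are constants $0<c \leq 1/8$ and $C>0$ such that the following hold for all $n \geq 3$ and $D \geq 2$.\\[3pt]
$(1)$ If $D \leq n^k$, then $\cB(n)$ has at most $CD(\log nD)^7/n$ elements in $[1,D]$.\\[3pt]
$(2)$ If $D \leq \exp(n^c)$, then $\cB(n,k)$ has at most $CD(\log nD)^7/n$ elements in $[1,D]$.\\[3pt]
$(3)$ If $D \leq cn^2/(\log n)^{12}$, then $\cB(n)$ has no element in $[1,D]$.
\end{theorem}

The theorem rests on a numerical criterion. Suppose that $n \geq 3e$. By the Barth--Larsen theorem and the self-intersection formula,
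$$
c(N)=\prod_{i=1}^e (1+a_iH), \qquad \prod_{i=1}^e (x-a_i) \in \nZ[x], \qquad \prod_{i=1}^e a_i=d
$$
for some complex numbers $a_1, \ldots, a_e$, which we call the \emph{Chern roots} of $X$. For a complete intersection they are the degrees of the equations. We say that $a,b \in \nC$ are \emph{$\eta$-close} if
$$
\max\{1,|a-b|\} \leq \eta \min\{|a|,|b|\}.
$$
For small $\eta$, this asks that $a$ and $b$ be large and that their ratio be near $1$.

\begin{theorem}\label{thm:roots}
Assume that $\eta:=12e^5\log(nd)/n \leq 1$.\\[3pt]
$(1)$ Two distinct Chern roots which are conjugate over $\nQ$ are $\eta$-close.\\[3pt]
$(2)$ If there are no indices $i \neq j$ such that $a_i$ and $a_j$ are $\eta$-close, then $X \subseteq \nP^r$ is a complete intersection.
\end{theorem}

For fixed $e$, the hypothesis allows $d$ to be exponential in $n$. One consequence is that a complete intersection with no two $\eta$-close degrees is recognized among smooth varieties by its Hilbert polynomial (Corollary \ref{cor:hilbert}).

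More can be said with the following statement from analytic number theory.
\begin{equation}\label{eq:QRH}
\text{There is $\theta<1$ such that no Dedekind zeta function has a zero with $\operatorname{Re}s>\theta$.} \tag{Z}
\end{equation}
A proof of \eqref{eq:QRH} is announced by Liu \cite[Theorem 17.1]{Liu}, following the case of Dirichlet $L$-functions in \cite{OpenAI}. These are very recent preprints, so we carry \eqref{eq:QRH} as a hypothesis. It is used only in the next theorem.

\begin{theorem}\label{thm:QRH}
Assume \eqref{eq:QRH}. There are absolute constants $0<c \leq 1/8$ and $C>0$ with the following property. Let $n \geq \max\{C,2e+1\}$ and $d \leq \exp(n^c)$. Then $n \geq 3e$, the Chern roots of $X$ are integers $\geq 2$, and $X \subseteq \nP^r$ is a complete intersection unless $d$ is divisible by a product $ab$ of two positive integers which are $C(\log nd)^6/n$-close. Moreover, $\cB(n)$ has at most $CD(\log nD)^7/n$ elements in $[1,D]$ whenever $2 \leq D \leq \exp(n^c)$.
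\end{theorem}

For example, if $d$ is prime in this situation, then $X$ is a hypersurface. We do not prove the conjecture for the excluded degrees; see Remark \ref{rem:open}.

\medskip

The key to Theorem \ref{thm:roots} is that a relative gap of size about $e^3\log(nd)/n$ between Harder--Narasimhan slopes of $N$ forces the corresponding subsheaf to be a subbundle (Proposition \ref{prop:gap}). The subsheaf defines a Schubert divisor in a Grassmann bundle, and the gap makes the volume of this divisor exponentially smaller than that of the bundle. The divisor is then too small to contain the preimage of a degeneracy locus. Cutting $N$ at the gaps, we obtain pieces whose Chern roots are clustered. If no two roots are close, then $N$ is filtered by line bundles, and a form of Faltings' criterion \cite{Faltings} applies. For Theorems \ref{thm:main} and \ref{thm:QRH}, we note that an irrational Chern root generates a number field in which nearly all primes up to $n/4$ split completely. Such fields are rare by a theorem of Lemke Oliver--Smith \cite{LS}, and \eqref{eq:QRH} rules them out in our range.

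The combination of positivity with topological congruences on Chern classes goes back, in codimension two, to \cite{HS}. Fedorov \cite{Fedorov} also works with the Chern roots and the slopes of $N$. He controls them through extremal rays, which requires $X$ to be Fano. No such condition is needed here.

\medskip

Section \ref{sec:chern} collects restrictions on the Chern classes of $N$. Theorem \ref{thm:roots} is proved in Section \ref{sec:proof1}, and Theorems \ref{thm:main} and \ref{thm:QRH} in Section \ref{sec:proof2}. Since hypersurfaces satisfy all our statements, we assume from now on that $e \geq 2$, so that $d \geq e+1 \geq 3$.

\section{Chern classes of the normal bundle in small codimension}\label{sec:chern}

\noindent By the Barth--Larsen theorem (see \cite[Section 3.2]{positivity}), the map $H^i(\nP^r,\nZ) \to H^i(X,\nZ)$ is bijective for $i \leq n-e$. If $n \geq e+2$, then moreover $X$ is simply connected and $\Pic(X)=\nZ H$. In particular, when $n \geq 3e$, every vector bundle of rank at most $e$ on $X$ has Chern roots in the sense above, and they are the roots of a monic polynomial in $\nZ[x]$.

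The bundle $N(-1)$ is globally generated, and $c_e(N)=dH^e$. Hence the numbers $\gamma_i:=c_i(N(-1))H^{n-i}/d$ satisfy
\begin{equation}\label{eq:gamma}
\gamma_i \geq 0, \qquad \gamma_0+\cdots+\gamma_e=d, \qquad c_1(N)H^{n-1}/d=\gamma_1+e \leq 2d.
\end{equation}
If $n \geq 2e+1$, then $\gamma_e>0$. Indeed, the tangent spaces of $X$ cover $\nP^r$ by the theorems of Zak and Fulton--Hansen (see \cite[Section 3.4]{positivity}), so the section of $N(-1)$ given by a general point of $\nP^r$ has a zero.

For a partition $\lambda$, the Schur class $s_\lambda=\det(c_{\lambda_p+q-p})_{p,q}$ of a globally generated bundle is the pullback of a Schubert class, so it is represented by an effective cycle. If it has degree zero, then it vanishes. By Pieri's formula, so does $s_{\lambda'}$ for every $\lambda' \supseteq \lambda$.

\subsection{A logarithmic bound for the codimension}

\begin{lemma}\label{lem:codim}
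If $n \geq 2e+1$ and $2\log_2 d+3 \leq \sqrt{n/2}$, then $e \leq 2\log_2 d+2$.
\end{lemma}

\begin{proof}
Let $M$ be the least even integer greater than $2\log_2 d+1$. Then $4 \leq M \leq 2\log_2d+3$, and it suffices to show that $e<M$. Suppose that $e \geq M$. Since $4M \leq M^2 \leq n/2<n-e$, we have $c_i(N(-1))=\gamma_iH^i$ with $\gamma_i \in \nZ$ for $i \leq 2M$. For $0 \leq i,k \leq M$, put
$$
T_{i,k}:=\det(\gamma_{i+q-p})_{1 \leq p,q \leq k}, \qquad T_{i,0}:=1.
$$
Then $s_{(i^k)}(N(-1))=T_{i,k}H^{ik}$, so $T_{i,k}$ is a nonnegative integer. It is in fact positive. Otherwise, take $k \geq 1$ minimal with $T_{i,k}=0$. The partition $\lambda=(e,i^{k-1})$ contains $(i^k)$ and has size at most $e+M^2 \leq n$. Thus $s_\lambda=c_e \cdot s_{(i^{k-1})}$ vanishes, although its degree is $d\gamma_eT_{i,k-1}>0$.

For $0<i,k<M$, the Desnanot--Jacobi identity reads
$$
T_{i,k}^2=T_{i-1,k}T_{i+1,k}+T_{i,k-1}T_{i,k+1}.
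$$
Let $\mathcal{L}$ be the discrete Laplacian, that is, the sum of the values at the four neighbors minus four times the value at the point. The inequality of arithmetic and geometric means shows that $u:=\log_2T$ satisfies $\mathcal{L}u \leq -2$. The function $v(i,k):=2i(M-i)k(M-k)/M^2$ satisfies $\mathcal{L}v \geq -2$, and $v=0 \leq u$ on the boundary of the square. By the minimum principle, $u \geq v$ everywhere. Therefore
$$
\log_2d \geq \log_2\gamma_{M/2}=u(M/2,1) \geq (M-1)/2,
$$
contrary to the choice of $M$.
\end{proof}

\subsection{Two restrictions on the Chern roots}
The first is an instance of Schoenberg's theorem on multiply positive sequences \cite{Schoenberg}, whose argument we recall.

\begin{lemma}\label{lem:sector}
If $n \geq 3e$, then every Chern root $a$ of $X$ satisfies $|\arg a|<\pi e^2/n$.
\end{lemma}

\begin{proof}
Write $c_i(N)=b_iH^i$, and put $k:=\lfloor n/e \rfloor$. The $k \times (k+e)$ matrix $(b_{q-p})_{p,q}$ has rank $k$. Its maximal minors are the coefficients of Schur classes of $N$ of codimension at most $ke \leq n$, so they are nonnegative. By a theorem of Gantmacher--Krein \cite[Chapter V]{GK}, a real vector with nonzero entries in the kernel of such a matrix has at least $k$ sign changes. This applies to the vector with entries $(-1)^q\operatorname{Re}(\zeta a^{-q})$, where $\zeta \in \nC$ is general. Hence the sequence $\operatorname{Re}(\zeta a^{-q})$, $1 \leq q \leq k+e$, has at most $e-1$ sign changes. This forces $(k+e-1)|\arg a|<\pi e$, and we have $k+e-1>n/e$.
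\end{proof}

The second is a congruence of Schwarzenberger type.

\begin{lemma}\label{lem:steenrod}
Let $p$ be a prime with $e<p \leq (n-3e)/2$. Then $\prod_i(x-a_i)$ is a product of linear factors modulo $p$.
\end{lemma}

\begin{proof}
Let $\bar a=(\bar a_1,\ldots,\bar a_e)$ be the roots in $\overline{\nF}_p$, and let $S_i$ be the $i$-th elementary symmetric polynomial in $e$ variables. The Steenrod operation $P^1$ is a derivation which raises classes of degree two to their $p$-th powers. Computing $P^1c_i(N)$ once by the splitting principle and once from $c_i(N)=S_i(\bar a)H^i$, we get
$$
\Big(\sum_j \bar a_j^p\,\partial_jS_i(\bar a)\Big)H^{i+p-1}=iS_i(\bar a)H^{i+p-1}=\Big(\sum_j \bar a_j\,\partial_jS_i(\bar a)\Big)H^{i+p-1}
$$
for $1 \leq i \leq e$. As $2(i+p-1) \leq n-e$, the class $H^{i+p-1}$ is nonzero modulo $p$. The resulting $e$ equations say that
$$
\sum_j \frac{\bar a_j^p-\bar a_j}{x-\bar a_j}=0.
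$$
Every root has multiplicity at most $e<p$, so taking residues gives $\bar a_j^p=\bar a_j$ for all $j$.
\end{proof}

\section{Proof of Theorem \ref{thm:roots}}\label{sec:proof1}

\noindent Throughout this section, $\eta \leq 1$. In particular, $n \geq 12e^5$. We put
$$
\delta:=\frac{4e^3\log(nd)}{n}, \qquad\text{so that}\qquad \eta=3e^2\delta.
$$
Slopes, on $X$ and on its subvarieties, are taken with respect to $H$ and normalized so that $\sO(1)$ has slope $1$.

Let $E$ be the quotient of $N$ by a term of its Harder--Narasimhan filtration, and suppose that $E$ is locally free of rank $m \geq 1$. List its Harder--Narasimhan slopes, with multiplicities, as $\mu_1 \geq \cdots \geq \mu_m$. They are rational numbers with denominators at most $e$. The global generation of $N(-1)$ and \eqref{eq:gamma} give
$$
\mu_m \geq 1 \quad\text{and}\quad \mu_1+\cdots+\mu_m \leq 2d.
$$
Choose $t \gg 0$ and $n-1$ general members of $|tH|$. Their successive intersections form a flag
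$$
\Gamma=Y_1 \subseteq Y_2 \subseteq \cdots \subseteq Y_n=X
$$
of smooth irreducible varieties with $\dim Y_k=k$. By Flenner's restriction theorem \cite[Theorem 7.1.1]{HL}, the Harder--Narasimhan factors of $E$ are locally free near $\Gamma$ and semistable on $\Gamma$. Recall that tensor products and Schur functors of semistable bundles on $\Gamma$ are semistable.

We start with an asymptotic form of the Le Potier--Simpson estimate.

\begin{lemma}\label{lem:sections}
Fix $1 \leq k \leq n$ and $\mu>0$. For $l \geq 1$, let $F_l$ be a torsion-free sheaf on $Y_k$ which is locally free near $\Gamma$ and satisfies $\mu_{\max}(F_l|_\Gamma) \leq l\mu$. Then
$$
h^0(Y_k,F_l) \leq \rank(F_l)\Big(\deg Y_k \cdot \frac{(l\mu)^k}{k!}+O(l^{k-1})\Big) \qquad (l \to \infty).
$$
\end{lemma}

\begin{proof}
Let $\sI$ be the ideal of $\Gamma$ in $Y_k$. A nonzero section of $F_l$ vanishes to finite order along $\Gamma$, and $\sI^i/\sI^{i+1}$ is a sum of $\binom{i+k-2}{i}$ copies of $\sO_\Gamma(-it)$. A bundle $V$ on $\Gamma$ has no sections if $\mu_{\max}(V)<0$, and otherwise $h^0(V) \leq \rank(V)(\mu_{\max}(V)\deg\Gamma+1)$. Since $\deg\Gamma=t^{k-1}\deg Y_k$, we obtain
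$$
h^0(Y_k,F_l) \leq \rank(F_l)\sum_{0 \leq i \leq l\mu/t}\binom{i+k-2}{i}\big((l\mu-it)t^{k-1}\deg Y_k+1\big).
$$
The sum has the asserted asymptotics.
\end{proof}

\begin{lemma}\label{lem:radius}
Every Chern root of $E$ has absolute value at most $(1+\delta)\mu_1$.
\end{lemma}

\begin{proof}
Let $\alpha_1,\ldots,\alpha_m$ be the roots, with $\rho:=|\alpha_1|$ maximal, and let $h_k$ be their complete symmetric function of degree $k$. The tautological class on $\nP(E|_{Y_k})$ is nef and has top self-intersection $h_k\deg Y_k$. Asymptotic Riemann--Roch and Lemma \ref{lem:sections}, applied to $S^lE|_{Y_k}$, give
$$
0 \leq h_k \leq \binom{k+m-1}{k}\mu_1^k \leq (n+1)^{m-1}\mu_1^k \qquad (1 \leq k \leq n).
$$
We may assume that $\rho \geq \mu_1$. Compare the coefficients of $x^n$ in
$$
\sum_k\alpha_1^kx^k=\prod_{i \geq 2}(1-\alpha_ix)\cdot\sum_kh_kx^k.
$$
This yields $\rho^n \leq (2n+2)^{m-1}\rho^{m-1}\mu_1^{n-m+1}$. Hence
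$$
\log(\rho/\mu_1) \leq 2e\log(nd)/n \leq \delta/2 \leq \log(1+\delta),
$$
as required.
\end{proof}

\begin{proposition}\label{prop:gap}
If $1 \leq j<m$ and $\mu_j-\mu_{j+1}>\delta\mu_1$, then the term $A$ of rank $j$ in the Harder--Narasimhan filtration of $E$ is a subbundle.
\end{proposition}

\begin{proof}
Put
$$
s:=\mu_1+\cdots+\mu_j, \qquad s':=s-(\mu_j-\mu_{j+1}), \qquad f:=j(m-j).
$$
Then $\det A=\sO_X(s)$, and the inclusion of $A$ induces a map $\omega \colon \sO_X(s) \to \wedge^jE$ with decomposable values. Its zero scheme $Z$ has codimension at least two, because $A$ is saturated. We have to show that $Z=\emptyset$.

Let $\varphi \colon G \to X$ be the Grassmann bundle of rank $j$ quotients of $E$, and let $\xi$ be the Pl\"ucker class, which is nef. The fibers have dimension $f$; let $\nu$ be their degree. Since $\varphi_*\xi^{f+k}$ is a polynomial in the Chern classes of $E$, we can write
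$$
\varphi_*\xi^{f+k}=\sigma_kH^k \quad (0 \leq k \leq n), \qquad \sigma_0=\nu.
$$
The map $\omega$ defines an effective divisor $\Theta \in |\xi-s\varphi^*H|$ containing $\varphi^{-1}(Z)$. We claim that
\begin{equation}\label{eq:sigma}
0 \leq \sigma_k-s\sigma_{k-1} \leq \nu\binom{k+f-1}{k}(s')^k \qquad (1 \leq k \leq n).
\end{equation}

Let $\Theta_k$ be the part of $\Theta$ over $Y_k$. It has dimension $k+f-1$, and
$$
\xi^{k+f-1}\cdot\Theta_k=(\sigma_k-s\sigma_{k-1})\deg Y_k.
$$
This gives the first inequality. For the second, put $V_l:=(\varphi_*\sO_G(l\xi))|_{Y_k}$ and $F_l:=\varphi_*\sO_{\Theta_k}(l\xi)$. For $l \geq 1$, there is an exact sequence
$$
0 \longrightarrow V_{l-1}(s) \xrightarrow{\ \omega\ } V_l \longrightarrow F_l \longrightarrow 0.
$$
Thus $F_l$ has projective dimension at most one, and it is locally free outside $Z \cap Y_k$, which has codimension at least two in $Y_k$. It follows that $F_l$ is torsion-free. Its rank is $\nu l^{f-1}/(f-1)!+O(l^{f-2})$.

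On $\Gamma$, the Harder--Narasimhan filtration reduces the structure group of $E$ to a parabolic subgroup $P \subseteq \mathrm{GL}_m$. The bundle $F_l|_\Gamma$ is associated with a $P$-module which is a quotient of $S^l(\wedge^j\nC^m/\wedge^j\nC^j)$. Each composition factor of the latter module is an irreducible representation of the Levi quotient, so it gives a semistable bundle on $\Gamma$. The slope of this bundle is a sum of $l$ numbers $\sum_{i \in I}\mu_i$ with $|I|=j$ and $I \neq \{1,\ldots,j\}$, and each of these numbers is at most $s'$. Hence $\mu_{\max}(F_l|_\Gamma) \leq ls'$. Lemma \ref{lem:sections} and asymptotic Riemann--Roch on $\Theta_k$ now give the second inequality in \eqref{eq:sigma}.

Suppose that $Z \neq \emptyset$. Let $z \geq 2$ be its codimension, and let $Z_0$ be a component of that codimension. Locally, $\omega$ is a morphism to the affine cone over a Grassmannian, and $Z$ is the fiber over the vertex. The cone has dimension $f+1$, so $z \leq f+1$. The ideal $\sI_Z$ is a quotient of $\wedge^{m-j}E \otimes (\det E)^{-1}(s)$, so $\sI_Z(2d)$ is globally generated. The pullbacks of $z-1$ general divisors from $H^0(\sI_Z(2d))$ meet $\Theta$ properly, since their base locus $\varphi^{-1}(Z)$ has codimension $z$ in $G$. The intersection has $\varphi^{-1}(Z_0)$ as a component. Put $k:=n-z$, and intersect with $\xi^{f+k}$. We get
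$$
\sigma_k\deg Z_0 \leq d(2d)^{z-1}(\sigma_{k+1}-s\sigma_k).
$$
By \eqref{eq:sigma}, the left side is at least $\nu s^k$, and the right side is at most $d(2d)^f\nu n^{f-1}(s')^{k+1}$. Now $s \leq \min\{2d,e\mu_1\}$, $f+2 \leq e^2$, and $k+1 \geq n-f \geq n/2$. Therefore
$$
1 \leq d(2d)^{f+1}n^{f-1}\Big(\frac{s'}{s}\Big)^{k+1} \leq (nd)^{2e^2}\exp\Big(-\frac{n}{2}\cdot\frac{\mu_j-\mu_{j+1}}{e\mu_1}\Big)<1,
$$
which is absurd.
\end{proof}

The last ingredient is a version of Faltings' criterion.

\begin{lemma}[{cf. \cite{Faltings}}]\label{lem:flag}
Suppose that $N=N_0 \supseteq N_1 \supseteq \cdots \supseteq N_e=0$ are subbundles with $N_{i-1}/N_i \cong \sO_X(b_i)$ and $1 \leq b_1 \leq \cdots \leq b_e$. Then $X \subseteq \nP^r$ is a complete intersection.
\end{lemma}

\begin{proof}
Let $\widehat{\nP}$ be the formal completion of $\nP^r$ along $X$. We use Ogus' form of Barth's theorem \cite[Section 4]{Ogus}: the map $H^q(\nP^r,\sO(b)) \to H^q(\widehat{\nP},\sO(b))$ is bijective for $q \leq n-e$ and all $b \in \nZ$.

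Let $0 \leq i<e$. Suppose that forms $F_1,\ldots,F_i$ cut out a scheme $W \supseteq X$ which is smooth of codimension $i$ along $X$ and satisfies $N_{X/W}=N_i$. For $i=0$, take $W=\nP^r$. Let $\sI$ be the ideal of $X$ in $W$, and put $b:=b_{i+1}$. The surjection $N_i \to \sO_X(b)$ is a section of $(\sI/\sI^2)(b)$. For $l \geq 2$, the bundle $(\sI^l/\sI^{l+1})(b)=S^lN_i^\vee \otimes \sO_X(b)$ is filtered by negative line bundles, so its $H^1$ is zero by Kodaira vanishing. Our section therefore lifts to a section of $\sO(b)$ on the completion of $W$ along $X$. The Koszul complex of $F_1,\ldots,F_i$ resolves $\sO_W$ near $X$ and has length $i \leq n-e$. By Ogus' theorem, the lifted section is the restriction of a form $F_{i+1}$ of degree $b$. Then $F_1,\ldots,F_{i+1}$ satisfy the inductive hypothesis.

In the end, the scheme cut out by $F_1,\ldots,F_e$ coincides with $X$ in a neighborhood of $X$. Each of its components has dimension at least $n \geq e$, and so meets $X$. Hence this scheme is $X$.
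\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:roots}]
Start with $E=N$. Let $j$ be the least index with $\mu_j-\mu_{j+1}>\delta\mu_1$, or $j=\rank E$ if there is none. By Proposition \ref{prop:gap}, the corresponding term $A \subseteq E$ is a subbundle. Replace $E$ by $E/A$ and repeat. We obtain a filtration of $N$ by subbundles, all of which are terms of the Harder--Narasimhan filtration. The Chern roots of $X$ are those of the successive pieces $A$.

Consider one piece $A \subseteq E$, of rank $j$, and write $\mu:=\mu_1$. Its slopes lie between $(1-(j-1)\delta)\mu$ and $\mu$, and their sum is the sum of its Chern roots. These roots are among those of $E$. By Lemma \ref{lem:radius}, every root $a$ of $A$ satisfies
$$
(1+\delta)\mu \geq \operatorname{Re}a \geq j\big(1-(j-1)\delta\big)\mu-(j-1)(1+\delta)\mu=\big(1-(j^2-1)\delta\big)\mu.
$$
Lemma \ref{lem:sector} gives $|\operatorname{Im}a| \leq 2\pi e^2\mu/n \leq \delta\mu$. Thus
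\begin{equation}\label{eq:cluster}
|a-\mu| \leq e^2\delta\mu=\eta\mu/3.
\end{equation}

If $2\eta\mu/3 \geq 1$, then any two roots $a,b$ of $A$ are $\eta$-close, because $\max\{1,|a-b|\} \leq 2\eta\mu/3$ and $|a|,|b| \geq 2\mu/3$.

Suppose instead that $2\eta\mu/3<1$. By \eqref{eq:cluster}, any two roots of $A$ are at distance less than $1$. A squarefree monic integral polynomial has a nonzero integer as its discriminant, so all the roots are equal to one integer $a$. This integer is the mean of the slopes of $A$. The slopes lie in an interval of length at most $e\delta\mu<1/e$ and have denominators at most $e$, so they all equal $a$. Thus $A(-a)$ is semistable with vanishing Chern classes. By Simpson's theorem \cite[Theorem 2]{Simpson}, such a bundle is an iterated extension of unitary flat bundles. As $X$ is simply connected, $A \cong \sO_X(a)^{\oplus j}$.

An irrational root belongs, together with all its conjugates, to a piece of the first kind. This proves $(1)$. Under the hypothesis of $(2)$, every piece has rank one or is of the second kind. The slopes of the pieces decrease, so Lemma \ref{lem:flag} applies.
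\end{proof}

\begin{corollary}\label{cor:hilbert}
Assume that $\eta \leq 1$ and that $X$ has the Hilbert polynomial of a complete intersection of type $(b_1,\ldots,b_e)$ in $\nP^r$. If there are no indices $i \neq j$ such that $b_i$ and $b_j$ are $\eta$-close, then $X \subseteq \nP^r$ is a complete intersection of this type.
\end{corollary}

\begin{proof}
By Riemann--Roch, the Hilbert polynomial determines $\prod_i(1-\exp(-a_ix))/(a_ix)$ modulo $x^{n+1}$. Taking logarithms, it determines $\sum_ia_i^{2k}$ for $1 \leq k \leq e$, since the Bernoulli numbers $B_{2k}$ are nonzero. So $a_i=\pm b_i$ after reordering, and the signs are positive by Lemma \ref{lem:sector}. Now apply Theorem \ref{thm:roots}.
\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:QRH}}\label{sec:proof2}

\noindent We write $\Delta_K$ for the absolute value of the discriminant of a number field $K$, and $\Nm$ for the absolute value of the norm to $\nQ$.

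\begin{lemma}\label{lem:field}
Assume that $\eta \leq 1$. Let $a$ be a Chern root of $X$ such that $K:=\nQ(a)$ has degree $m \geq 2$. Then $\Nm(a)$ divides $d$, we have $\Nm(a) \geq \eta^{-m}$ and $\Delta_K \leq d^{m-1}$, and all but at most $2e\log_2d$ of the primes $p \leq n/4$ split completely in $K$.
\end{lemma}

\begin{proof}
The minimal polynomial $Q$ of $a$ divides $\prod_i(x-a_i)$ in $\nZ[x]$, so $\Nm(a)$ divides $d$. Its roots are pairwise $\eta$-close by Theorem \ref{thm:roots}. Hence $\Nm(a) \geq \eta^{-m}$, and
$$
\Delta_K \leq |\operatorname{disc}Q| \leq \Nm(a)^{m-1} \leq d^{m-1}.
$$
If $e<p \leq n/4$ and $p \nmid \operatorname{disc}Q$, then $Q$ has $m$ distinct roots in $\nF_p$ by Lemma \ref{lem:steenrod}, so $p$ splits completely.
\end{proof}

The next lemma counts the possible roots in a given field.

\begin{lemma}\label{lem:lattice}
Let $K$ be a number field of degree $m \geq 2$, and let $R,T \geq 1$. Consider the algebraic integers generating $K$ whose conjugates have absolute values at most $T$ and mutual distances at most $R$. Their number is $O_m(TR^{m-1}\Delta_K^{-1/m^2})$.
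\end{lemma}

\begin{proof}
Put $\|x\|:=\max|\iota x-\iota'x|$, where $\iota,\iota'$ run over the complex embeddings of $K$. This is a norm on $(K \otimes \nR)/\nR$, which contains the lattice $\mathcal{O}_K/\nZ$ of rank $m-1$. By considering discriminants, we see that $\|x\| \geq 1$ for every nonzero lattice vector, and that $\|x\| \geq \Delta_K^{1/m^2}$ if $x \in \mathcal{O}_K$ generates $K$.

Let $\lambda_1 \leq \cdots \leq \lambda_h$ be the successive minima not exceeding $R$, attained at independent vectors $x_1,\ldots,x_h$. We may assume that some generator of $K$ in $\mathcal{O}_K$ has norm $\|\cdot\|$ at most $R$. It lies in the $\nQ$-span of $1,x_1,\ldots,x_h$, so the $x_i$ together generate $K$. Then some combination of them with coefficients in $\{0,\ldots,m^2\}$ generates $K$, since only $\binom m2$ hyperplanes have to be avoided. Hence $\lambda_h \gg_m \Delta_K^{1/m^2}$. The number of lattice vectors with $\|x\| \leq R$ is
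$$
O_m\Big(\prod_{i \leq h}R/\lambda_i\Big)=O_m\big(R^{m-1}\Delta_K^{-1/m^2}\big),
$$
and each of them has at most $2T+1$ admissible lifts to $\mathcal{O}_K$.
\end{proof}

To count the fields, we use the following consequence of \cite[Definition 1.8 and Theorem 1.9]{LS}.

\begin{theorem}[Lemke Oliver--Smith]\label{thm:LS}
Fix an integer $g \geq 2$ and $0<\beta<1$. There is a constant $y_0$ with the following property. Call a Galois number field $L \neq \nQ$ of degree at most $g$ \emph{exceptional} if its Galois group has a faithful irreducible character $\chi$ such that
$$
\Big|\sum_{p \leq y,\ p \nmid \Delta_L}\chi(\operatorname{Frob}_p)\Big| \geq \frac{y}{2\log y} \quad\text{for some } y \geq \max\big\{y_0,(\log\Delta_L)^{2+g/(2\beta)}\big\}.
$$
Then the number of exceptional fields with $\Delta_L \leq \Delta$ is $O_{g,\beta}(\Delta^{2\beta})$.
\end{theorem}

\begin{lemma}\label{lem:sum}
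For each integer $k \geq 2$, there is $c>0$ such that the following holds for $n$ large. Let $\mathcal{K}$ be the set of number fields $K$ with $2 \leq [K:\nQ] \leq k$ and $\log\Delta_K \leq kn^c$ in which all but at most $\sqrt n$ of the primes $p \leq n/4$ split completely. Then
$$
\sum_{K \in \mathcal{K}}\Delta_K^{-1/k^2}=O_k(1).
$$
\end{lemma}

\begin{proof}
Put $g:=k!$ and $\beta:=1/(4k^2g^2)$, and choose $c$ with $c(2+g/(2\beta))<1$. The Galois closure $\widetilde K$ of $K \in \mathcal{K}$ has degree at most $g$ and discriminant at most $\Delta_K^g$. It is the compositum of the fixed fields $L$ of the kernels of the nontrivial irreducible characters $\chi$ of its Galois group. There are fewer than $g$ such characters. A prime which splits completely in $K$ also does so in $L$, and it contributes $\chi(1)$ to the sum in Theorem \ref{thm:LS}. Taking $y=n/4$ and using the prime number theorem, we see that every such $L$ is exceptional.

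As $\widetilde K$ has $O_k(1)$ subfields, the number of $K \in \mathcal{K}$ with $\Delta_K \leq \Delta$ is $O_k(\Delta^{2\beta g^2})=O_k(\Delta^{1/(2k^2)})$. Summing over dyadic ranges of $\Delta_K$ gives the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $c \leq 1/8$ as in Lemma \ref{lem:sum}. Any bounded range of $n$ is covered by enlarging $C$ and shrinking $c$ at the end, so we may assume that $n$ is large in terms of $k$. Then $D \leq \exp(n^c)$ in all three parts. Suppose that $X$ is not a complete intersection, $n \geq 2e+1$, and $d \leq D$. Lemma \ref{lem:codim} gives $e \leq 2\log_2D+2$. Hence
$$
\eta \leq \eta_0:=C_0(\log nD)^6/n \leq 1
$$
for an absolute constant $C_0$. By Theorem \ref{thm:roots} and Lemma \ref{lem:sector}, one of the following occurs.\\[3pt]
\indent $(a)$ $d$ is divisible by a product $ab$ of integers with $1/\eta_0 \leq a \leq b \leq (1+\eta_0)a$.\\[3pt]
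\indent $(b)$ Some Chern root $a$ has degree $m \geq 2$ over $\nQ$.\\[3pt]
In both cases $d \geq \eta_0^{-2}$, by Lemma \ref{lem:field} in case $(b)$. This proves $(3)$.

The number of integers $d \leq D$ as in $(a)$ is at most
\begin{equation}\label{eq:count}
D\sum_{1/\eta_0 \leq a \leq D}\frac{\eta_0a+1}{a^2} \leq 2\eta_0D(1+\log D).
\end{equation}

In case $(b)$, we have $m \leq k$. This is clear for $(2)$, and for $(1)$ it follows from $\eta_0^{-m} \leq d \leq n^k$. By Lemma \ref{lem:field}, the field $K=\nQ(a)$ belongs to $\mathcal{K}$, and $\Nm(a)$ divides $d$. Let $T$ be the power of two for which the largest absolute value of a conjugate of $a$ lies in $(T/2,T]$. The conjugates are pairwise $\eta_0$-close, so
$$
1/\eta_0 \leq T \leq 2D, \qquad \Nm(a) \geq (T/4)^m,
$$
and their mutual distances are at most $\eta_0T$. For given $K$ and $T$, Lemma \ref{lem:lattice} leaves $O_k(\eta_0T^m\Delta_K^{-1/k^2})$ choices of $a$. Each choice accounts for at most $D(4/T)^m$ values of $d$. There are $O(\log D)$ values of $T$. Summing over $K$ by Lemma \ref{lem:sum}, we find that case $(b)$ accounts for $O_k(\eta_0D\log D)$ degrees. Together with \eqref{eq:count}, this proves $(1)$ and $(2)$.
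\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:QRH}]
We may assume that $\theta \geq 1/2$. Put $\theta':=(1+\theta)/2$, and fix $0<c<\min\{1/8,1-\theta'\}$. For $n$ large, Lemma \ref{lem:codim} gives $e \leq 2\log_2d+2$, so $\eta \leq C_0(\log nd)^6/n \leq 1$ and $n \geq 3e$.

Suppose that a Chern root generates a field $K$ of degree $m \geq 2$, and put $y:=n/4$. Let $\Lambda_K$ be the von Mangoldt function on the ideals of $\mathcal{O}_K$. Then
$$
\Psi:=\sum_{\Nm\mathfrak{a} \leq y}\Lambda_K(\mathfrak{a})\Big(1-\frac{\Nm\mathfrak{a}}{y}\Big)=\frac{1}{2\pi i}\int_{\operatorname{Re}s=2}-\frac{\zeta_K'}{\zeta_K}(s)\,\frac{y^s\,ds}{s(s+1)}.
$$
The standard estimates for the zeros of $\zeta_K$ and for its logarithmic derivative \cite[Section 5]{LO}, combined with \eqref{eq:QRH}, give
$$
\frac{\zeta_K'}{\zeta_K}(s)+\frac{1}{s-1} \ll_\theta \log\Delta_K+m\log(|s|+2) \qquad (\theta' \leq \operatorname{Re}s \leq 2).
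$$
We move the contour to $\operatorname{Re}s=\theta'$. Since $\log\Delta_K \leq mn^c$ by Lemma \ref{lem:field}, we obtain
$$
\Psi=y/2+O_\theta(mn^cy^{\theta'})=y/2+o(my).
$$
On the other hand, all but $O(n^{2c})$ primes up to $y$ split completely in $K$, so the prime number theorem gives $\Psi \geq my/2-o(my)$. Both error terms are uniform in $K$. As $m \geq 2$, this is impossible for $n$ large.

Hence the Chern roots are integers. They are positive by Lemma \ref{lem:sector}, and none equals $1$ because $\prod_i(a_i-1)=\gamma_e>0$. Their product is $d$, so Theorem \ref{thm:roots} gives the divisibility statement. The bound for $\cB(n)$ follows from \eqref{eq:count}.
\end{proof}

\begin{remark}\label{rem:open}
One would like to prove Hartshorne's conjecture for all $d \leq \exp(n^c)$. Under \eqref{eq:QRH}, the only remaining case is that of integral Chern roots two of which are close, and our argument does not decide it. For instance, suppose that $\nP^r$ carried a nontrivial rank two bundle $F$ with $c_1(F)=c_2(F)=0$. A general section of a globally generated twist $F(a)$ would vanish on a smooth variety with Chern roots $a,a$ which is not a complete intersection. Theorem \ref{thm:roots} says nothing about this variety once $a \geq 1/\eta$.
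\end{remark}

\end{document}
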